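\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{On singularities of the 3D Euler equations with vorticity below the Type I rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a finite energy $C^{1,\alpha}$ solution of the unforced 3D Euler equations which blows up at $t=0$, although its vorticity is bounded by $C/(|t|\log(e/|t|))$. This is slower than the Type I rate $1/|t|$, and no singularity can be slower. Thus the logarithm in the small Type I criterion for the vorticity cannot be removed, and the double exponential estimate of Beale, Kato and Majda is attained. Under a Type I bound on the velocity gradient the logarithm can be removed, both for the Euler and for the 2D Boussinesq equations.

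\medskip
\noindent{\bf keywords:} Euler equations, Boussinesq equations, Type I condition, blow-up rate
\end{abstract}

\section{Introduction}

Our subject is the incompressible Euler system
\begin{equation}\label{euler}
\partial_t v+(v\cdot\nabla)v=-\nabla p,\qquad \nabla\cdot v=0\qquad\text{in }\ \R^3\times[-1,0),
\end{equation}
with vorticity $\omega=\curl v$. For $0<\alpha<1$, a \emph{classical solution of class $C^{1,\alpha}$} is a solution $v\in L^\infty_{loc}([-1,0);C^{1,\alpha})\cap C([-1,0);L^2)$ with compactly supported vorticity. The system is locally well-posed in this class (see \cite{MB}). We say that $v$ \emph{blows up} at $t=0$ if $\|v(t)\|_{C^{1,\alpha}}$ is unbounded as $t\to0^-$. By the Beale--Kato--Majda criterion \cite{BKM}, this happens exactly when
\[
\int_{-1}^0\|\omega(t)\|_{L^\infty}\,dt=+\infty .
\]
The transformations $v(x,t)\mapsto\lambda^{a}v(\lambda x,\lambda^{a+1}t)$ preserve \eqref{euler}, and every one of them singles out the rate $1/|t|$ for $\nabla v$ and $\omega$.

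\begin{defin}
A blow-up at $t=0$ is of \emph{Type I with respect to $v$} if $|t|\,\|\nabla v(t)\|_{L^\infty}$ is bounded, and of \emph{Type I with respect to $\omega$} if $|t|\,\|\omega(t)\|_{L^\infty}$ is bounded.
\end{defin}

A Type I blow-up with respect to $v$ cannot have a small constant: every singularity satisfies $\limsup|t|\,\|\nabla v(t)\|_{L^\infty}\ge1$ (Chae \cite{Ch}; see also \cite{CC}). For the 2D Boussinesq system
\begin{equation}\label{bou}
\partial_tv+(v\cdot\nabla)v=\theta e_1-\nabla p,\qquad \nabla\cdot v=0,\qquad \partial_t\theta+v\cdot\nabla\theta=0,
\end{equation}
the standard model of \eqref{euler}, Chae and Wolf \cite{CW} obtained the same statement with the constant $2$. The known results for the quantities in the Beale--Kato--Majda criteria are weaker by a logarithm. In \cite{CW} a blow-up of \eqref{bou} is excluded if $t^2\log(1/|t|)\,\|\nabla\theta(t)\|_{L^\infty}$ is eventually small. For \eqref{euler}, Ingimarson and Kukavica \cite{IK} proved that a singularity satisfies
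\begin{equation}\label{lower}
\liminf_{t\to0^-}\frac{\int_{-1}^t\|\omega\|_{L^\infty}}{\log\log(1/|t|)}\ge c,
\qquad
\limsup_{t\to0^-}\,|t|\log(1/|t|)\,\|\omega(t)\|_{L^\infty}\ge c,
\end{equation}
with $c>0$. They work in $H^r$, $r>5/2$. The bounds also hold in every class $C^{1,\alpha}$, as we recall in Section 2.1.

The logarithm comes from the logarithmic Sobolev inequality and violates the scaling, so one may suspect that it is a defect of the proofs. The question is whether the vorticity of a singular solution has to reach the rate $1/|t|$. We show that it does not, and that \eqref{lower} is exact.

\begin{thm}\label{main}
There exist $\alpha\in(0,1)$, $C>0$ and a classical solution $v$ of \eqref{euler} of class $C^{1,\alpha}$ which blows up at $t=0$ and satisfies
\begin{equation}\label{rate}
\|\omega(t)\|_{L^\infty}\le\frac{C}{|t|\log(e/|t|)}\qquad\forall\,t\in[-1,0).
\end{equation}
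The initial velocity $v(-1)$ has compact support and is $C^\infty$ outside the origin.
\end{thm}

\begin{cor}\label{sharp}
Every classical solution of class $C^{1,\alpha}$ which blows up at $t=0$ satisfies \eqref{lower} with $c=c(\alpha)>0$. For the solution of Theorem \ref{main} both limits in \eqref{lower} are finite. Moreover, for this solution there are $c,C>0$ such that, for all $t$ close to $0$,
\begin{equation}\label{dexp}
\exp\exp\Big(c\int_{-1}^t\|\omega\|_{L^\infty}\Big)\le\|v(t)\|_{C^{1,\alpha}}\le\exp\exp\Big(C\int_{-1}^t\|\omega\|_{L^\infty}\Big).
\end{equation}
\end{cor}

\begin{rem}
(a) The first $C^{1,\alpha}$ singularity in $\R^3$ is due to Elgindi \cite{E}; see \cite{EGM} for finite energy. C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} gave a multiscale construction. The range $\alpha<1/3$ is reached in \cite{Sh,JC,SWZZ,BaC}. The solutions of \cite{E,EGM,CMZ,Sh,JC,SWZZ} have $\|\omega(t)\|_{L^\infty}$ comparable to $1/|t|$, and \cite{BaC} prescribes no rate. Blow-up from smooth data without boundary has recently been obtained by OpenAI (see the exposition \cite{Z}) and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. We know of no earlier classical solution which blows up with $|t|\,\|\omega(t)\|_{L^\infty}\to0$.

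(b) The upper bound in \eqref{dexp} is the estimate of \cite{BKM}. Kiselev and \v Sver\'ak \cite{KS} showed that its two-dimensional counterpart is attained in a disk, at the boundary and in infinite time. Here it is attained in the whole space, along one solution approaching a singularity.

(c) The exponent $\alpha$ in Theorem \ref{main} is a small absolute constant. We do not decide whether \eqref{rate} can occur at a singularity with data in $H^r$, $r>5/2$, or whether the logarithm in \cite{CW} is necessary for \eqref{bou}.
\end{rem}

The solution of Theorem \ref{main} cannot be of Type I with respect to $v$. Indeed, under that condition, with any constant, the logarithm disappears. This complement is elementary.

\begin{thm}\label{typeI}
Let $M>0$, $0<\alpha<1$ and $p_0>2$. There is $\varepsilon>0$, depending only on these numbers, with the following properties.
\begin{itemize}
\item[(i)] A classical solution of \eqref{euler} of class $C^{1,\alpha}$ does not blow up at $t=0$ if
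\[
\limsup_{t\to0^-}|t|\,\|\nabla v(t)\|_{L^\infty}<M,\qquad\limsup_{t\to0^-}|t|\,\|\omega(t)\|_{L^\infty}<\varepsilon .
\]
\item[(ii)] A solution $(v,\theta)\in C([-1,0);W^{2,p_0}(\R^2))$ of \eqref{bou} stays bounded in $W^{2,p_0}$ if
\[
\limsup_{t\to0^-}|t|\,\|\nabla v(t)\|_{L^\infty}<M,\qquad\limsup_{t\to0^-}t^2\|\nabla\theta(t)\|_{L^\infty}<\varepsilon .
\]
\end{itemize}
\end{thm}

\begin{rem}
We describe the proof of Theorem \ref{main}. The solution is built in generations. During one generation $s=\log(1/|t|)$ grows by a bounded factor, so \eqref{rate} allows only $\int\|\omega\|_{L^\infty}dt=O(1)$. A planar flow whose vorticity is spread over $L$ dyadic scales turns this amount into a stretching by $e^{cL}$ at the origin. Later generations can therefore start with amplitude $e^{-cL}$ at length scale $e^{-CL}$, which is H\"older regularity.

To use the whole amount, the planar vorticity has to follow the curve $1/(s|t|)$ over about $s$ dyadic time intervals, and a planar flow cannot amplify itself. We drive it by a chain of very weak nested vortex rings. The rings are selected by a feedback rule, so that their total stretching is comparable to $1/|t|$ throughout. The chain occupies only $s^{O(1)}$ dyadic scales, which we arrange to be at most $L$. For this we need estimates for the rings which are uniform in the enormous anisotropy created by earlier generations (Lemmas \ref{ring} and \ref{chain}).

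Several ingredients have a history. A strain much larger than the vorticity, produced by many scales, is the basis of \cite{E}. Nested rings, each moving in the linear field of the larger ones, are used in \cite{CMZ,BaC}. Our planar flow is a smoothed Bahouri--Chemin flow \cite{BC}. Large deformation by flows of this type was exploited by Bourgain and Li \cite{BL}, and used to stretch smaller vortices by Jeong and Yoneda \cite{JY}. Planar flows in an axial strain go back to Lundgren \cite{Lu}. An iteration through exact smooth solutions also appears in the construction presented in \cite{Z}.
\end{rem}

\section{Proof of the Main Theorems}

We write $\|\cdot\|_p$ for the norm of $L^p$. Time integrals without limits are over $[-1,0]$.

\subsection{The lower bounds}

In this subsection $c,C$ depend only on $\alpha$ or $p_0$, while $K$ may depend on the solution. For a classical solution of \eqref{euler} put $Z(t)=e+\|v(t)\|_2+\|\omega(t)\|_{C^\alpha}$. We use the conservation of energy and the following standard estimates (see \cite[Chapters 3 and 4]{MB}):
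\begin{gather}
\|v(t)\|_{C^{1,\alpha}}\le CZ(t),\qquad Z(t)\le Z(t_0)\exp\Big(C\int_{t_0}^t\|\nabla v\|_\infty\Big),\label{Z1}\\
\|\nabla v\|_\infty\le C\big(1+\|v\|_2+\|\omega\|_\infty\log Z\big).\label{Z2}
\end{gather}
By Gronwall's lemma they give, with $K$ depending only on $\alpha$ and an upper bound for $Z(-1)$,
\begin{equation}\label{Z3}
\log Z(t)\le K\exp\Big(C\int_{-1}^t\|\omega\|_\infty\Big).
\end{equation}

\begin{proof}[\bf Proof of Corollary \ref{sharp}, given Theorem \ref{main}]
By \eqref{Z1}, if $|t_0|Z(t_0)$ is small for some $t_0$, then $Z\le2Z(t_0)$ on $[t_0,0)$. So blow-up forces $Z(t)\ge c/|t|$. Together with \eqref{Z3} this gives the first inequality in \eqref{lower}, which implies the second. Under \eqref{rate} we have $\int_{-1}^t\|\omega\|_\infty\le K\log\log(e/|t|)$. Hence $Z(t)\ge c/|t|$ gives the lower bound in \eqref{dexp}. The upper bound follows from \eqref{Z3}.
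\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{typeI}]
We consider $t$ close to $0$, and use $\|\nabla v\|_p\le Cp\|\omega\|_p$ for $2\le p<\infty$.

(i) The vorticity equation gives $\frac d{dt}\|\omega\|_p\le\|\omega\|_\infty\|\nabla v\|_p\le Cp\varepsilon|t|^{-1}\|\omega\|_p$. Hence $\|\nabla v\|_p\le K|t|^{-1/4}$ if $p\varepsilon$ is small. By \eqref{Z1}, $Z\le K|t|^{-CM}$. We interpolate:
\[
\|\nabla v\|_\infty\le K\|\nabla v\|_p^{1-\sigma}Z^\sigma,\qquad\sigma=\frac3{3+\alpha p}.
\]
Choose $p$ with $CM\sigma\le1/4$, and then $\varepsilon$. We get $\|\nabla v\|_\infty\le K|t|^{-1/2}$, and $Z$ is bounded by \eqref{Z1}.

(ii) For $p\ge p_0$ we have
\[
\tfrac d{dt}\|\omega\|_p\le\|\nabla\theta\|_p,\qquad\tfrac d{dt}\|\nabla\theta\|_p\le Cp\varepsilon\,t^{-2}\|\omega\|_p .
\]
If $Cp\varepsilon\le5/16$, comparison with $(K|t|^{-1/4},\frac K4|t|^{-5/4})$ gives $\|\omega\|_p\le K|t|^{-1/4}$. By \cite[Section 2]{CW}, the function $\Psi=\|\nabla\omega\|_{p_0}+|t|\,\|\nabla^2\theta\|_{p_0}$ satisfies
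\[
\Psi'\le\big(2\|\nabla v\|_\infty+|t|^{-1}+C|t|\,\|\nabla\theta\|_\infty\big)\Psi .
\]
Thus $\|\nabla^2v\|_{p_0}\le K|t|^{-2M-2}$ if $\varepsilon$ is small. Interpolating as in (i), now with $\sigma=2/(2+(1-2/p_0)p)$, we get $\|\nabla v\|_\infty\le K|t|^{-1/2}$ for large $p$. By \cite{CW}, the condition $\limsup|t|\,\|\nabla v\|_\infty<2$ implies boundedness in $W^{2,p_0}$.
\end{proof}

\subsection{Strains and a gluing lemma}

The rest of the paper proves Theorem \ref{main}. From now on $c,C$ are positive absolute constants, and $X\approx Y$ means $cY\le X\le CY$. We fix an even function $\chi\in C_c^\infty(-2,2)$, nonincreasing on $\R_+$ and equal to $1$ near $[-1,1]$.

A vector field $u$ is \emph{symmetric} if each $u_i$ is odd in $x_i$ and even in the other variables. Then $u(0)=0$ and $\nabla u(0)$ is diagonal. All equations below preserve this symmetry.

A \emph{strain} is a continuous function $A=\diag(a_1,a_2,a_3)$ on $[-1,0]$ with $a_1,a_2\ge0$ and $a_3=-a_1-a_2$. We set $|A|=a_1+a_2$ and
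\[
G(t)=\diag(G_1,G_2,G_3)=\exp\Big(-\int_t^0A\Big),\qquad g=\max(G_1,G_2),
\]
\[
D_i=\int a_i,\qquad M_i=\sup_t|t|\,G_i(t)\qquad(i=1,2).
\]
When $A$ carries a superscript, so do these quantities. For $i=1,2$ the function $G_i$ is nondecreasing, and
\begin{equation}\label{G}
G_1G_2G_3=1,\qquad G_3^{-1}\le G_i\le1,\qquad M_i\le\int G_i\le M_i\log(e/M_i).
\end{equation}
Increasing $a_1$ or $a_2$ can only decrease $G_1,G_2,G_3^{-1}$. If $|A|\le1/\tau$ with $\tau\le1$, then $G_3\le e$ on $[-\tau,0]$.

Perturbations of the linear flow $Ax$ are governed by
\begin{equation}\label{EA}
\partial_tu+((Ax+u)\cdot\nabla)u+Au+\nabla p=f,\qquad\dv u=0,
\end{equation}
where always $\nabla p\in L^2$. The substitution $x=G(t)y$ removes the unbounded coefficient. For $f=0$ the usual energy method therefore gives a unique local solution for data in $H^\infty=\bigcap_kH^k$, with
\begin{equation}\label{Hk}
\|u(t)\|_{H^k}\le\|u(-1)\|_{H^k}\exp\Big(C(k)\int_{-1}^t(|A|+\|\nabla u\|_\infty)\Big).
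\end{equation}
The solution continues as long as this integral is finite. The case $A=0$ is \eqref{euler}.

Let $L\ge1$. A \emph{flow of size $L$} is a symmetric solution $v\in C([-1,0];H^\infty)$ of \eqref{euler} such that $\nabla v(0,\cdot)$ is a strain and
\begin{equation}\label{size}
\sup_t\|v(t)\|_{H^6}\le e^L,\qquad\int\|\nabla v\|_\infty\le L .
\end{equation}
A \emph{module of size $L$ over $A$} is a symmetric solution $u\in C([-1,0];H^\infty)$ of \eqref{EA}, for some $f$, such that $\int\|\nabla u\|_\infty\le L$ and, for all $t$,
\begin{equation}\label{module}
\|u\|_{H^6}\le e^LN^{1/2},\qquad\|f\|_2\le e^LN^{-1/2},\qquad\||x|^{1/2}u\|_2+\||x|^{3/2}\nabla u\|_2\le e^LN^2 .
\end{equation}
Here $N=e^{C_0L}$, and the absolute constant $C_0\ge2$ is fixed by the next lemma.

\begin{lem}\label{glue}
If $C_0$ is large, the following holds. Let $v$ be a flow of size $L$ with strain $A$, let $u$ be a module of size $L$ over $A$, and put $\ell=N^{-6}$. Then \eqref{euler} has a symmetric solution $\tilde v\in C([-1,0];H^\infty)$ which satisfies \eqref{size} with $CL$ in place of $L$, and
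\[
\|\nabla\tilde v-\nabla v-(\nabla u)(\cdot/\ell)\|_\infty\le e^{-L}\quad\text{on }[-1,0].
\]
The difference $\tilde v(-1)-v(-1)$ is supported in $\{|x|\le e^{-L}\}$.
\end{lem}

\begin{proof}
The constants in the estimates of this proof do not depend on $C_0$. Let $u_\ell=\ell u(\cdot/\ell)$ and $U=v+u_\ell$. Then $U$ solves \eqref{euler} with the force
\[
F=\ell f(\cdot/\ell)+((v-Ax)\cdot\nabla)u_\ell+(\nabla v-A)u_\ell .
\]
Since $|\nabla v-A|\le Ce^L|x|^{1/2}$ and $|v-Ax|\le Ce^L|x|^{3/2}$, we have
\[
\|F\|_2\le\ell^{5/2}\big(e^LN^{-1/2}+Ce^{2L}\ell^{1/2}N^2\big)\le Ce^{2L}\ell^{5/2}N^{-1/2}.
\]
Also $\|U\|_{H^6}\le2e^L\ell^{-7/2}N^{1/2}$ and $\int\|\nabla U\|_\infty\le2L$.

Multiply $u(-1)$ by $\chi(|x|/N^5)$, correct the divergence by Bogovskii's operator on $\{N^5<|x|<2N^5\}$ (see \cite[Section III.3]{Ga}), and symmetrize. This gives a smooth symmetric divergence free field $\bar u$, supported in $\{|x|\le2N^5\}$, with $\|\bar u\|_{H^6}\le C\|u(-1)\|_{H^6}$ and
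\[
\|\bar u-u(-1)\|_2\le C\|u(-1)\|_{L^2(|x|\ge N^5)}\le Ce^LN^{-1/2}.
\]
Let $\tilde v$ solve \eqref{euler} with datum $v(-1)+\ell\bar u(\cdot/\ell)$. The claim on the support holds because $2\ell N^5\le e^{-L}$.

We use the inequality $\|\nabla h\|_\infty\le C\|h\|_2^{7/12}\|h\|_{H^6}^{5/12}$. At $t=-1$, and afterwards as long as $\|\nabla(\tilde v-U)\|_\infty\le1$, the $L^2$ estimate for the difference and \eqref{Hk} give
\[
\|\tilde v-U\|_2\le e^{CL}\ell^{5/2}N^{-1/2},\qquad\|\tilde v\|_{H^6}+\|U\|_{H^6}\le e^{CL}\ell^{-7/2}N^{1/2}.
\]
The powers of $\ell$ cancel in the interpolation, so $\|\nabla(\tilde v-U)\|_\infty\le e^{CL}N^{-1/12}$. This is at most $e^{-L}$ if $C_0$ is large. By continuity, $\tilde v$ exists and obeys these bounds on $[-1,0]$.
\end{proof}

\subsection{Planar modules}

\begin{lem}\label{planar}
There is an absolute constant $\delta_0\in(0,1)$ with the following property. Let $A$ be the strain of a flow of size $L$, let $\{i,k\}=\{1,2\}$, and let $\Omega=\beta G_i$, where $\beta>0$ and $\int\Omega\le\delta_0$. Then there is a module $u$ of size $CL$ over $A$ such that
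\begin{gather*}
\|\curl u\|_\infty\le\Omega+e^{-L},\qquad\|\nabla u\|_\infty\le CL\Omega+e^{-L},\\
\partial_iu_i(0,t)=0,\qquad\partial_ku_k(0,t)\approx L\Omega(t).
\end{gather*}
\end{lem}

\begin{proof}
Let $i=1$. Write $z=(x_2,x_3)$, $A_\perp=\diag(a_2,a_3)$ and $\nabla^\perp=(-\partial_3,\partial_2)$. Note that $e^{-L}\le G_1\le1$, $\beta\le e^L$ and $|A|\le Ce^L$. Let $\rho$ be smooth, odd and supported in $[-2,2]$, with $0\le\rho\le1$ on $\R_+$, $\rho=1$ on $[e^{-5L},1]$, and $|\rho^{(n)}|\le C(n)e^{5nL}$. For a parameter $\sigma\in[0,1]$ we solve in $\R^2$
\[
\partial_t\zeta+(A_\perp z+U)\cdot\nabla\zeta=0,\qquad U=\nabla^\perp\psi,\qquad\psi=\Omega\,\Delta^{-1}\zeta,\qquad\zeta(-1)=\sigma\rho(x_2)\rho(x_3).
\]
Since $\Omega'=a_1\Omega=-(a_2+a_3)\Omega$, this is the vorticity form of
\begin{equation}\label{2D}
\partial_tU+((A_\perp z+U)\cdot\nabla)U+A_\perp U+\nabla p=0 .
\end{equation}

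Suppose that $\int_{-1}^t\|\nabla U\|_\infty\le L$. Up to time $t$ the flow map and its inverse are $e^{2L}$-Lipschitz. By symmetry they change each of $|x_2|,|x_3|$ by a factor at most $e^{2L}$. So $|\zeta|\le1$, $|\nabla\zeta|\le Ce^{7L}$ and $\supp\zeta\subset\{|z|\le3e^{2L}\}$. Splitting the singular integral at distance $e^{-7L}$, we find
\[
\|\nabla U\|_\infty\le CL\Omega .
\]
If $C\delta_0\le1/2$, this improves the assumption. Hence these bounds hold on $[-1,0]$.

For $\sigma=1$ we have $x_2x_3\zeta\ge0$ everywhere and $\zeta=1$ on $[e^{-3L},e^{-2L}]^2$. Therefore
\[
\partial_2U_2(0,t)=\frac\Omega\pi\int_{\R^2}\frac{x_2x_3}{|z|^4}\,\zeta\,dz\ge cL\Omega .
\]

Next, $\|\partial_\sigma^jU\|_{H^n}\le e^{C(j,n)L}$ for all $j,n$. For $j=0$ this is the planar version of \eqref{Hk}. For $j\ge1$ we use induction on $j$ and, for fixed $j$, on $n$. Apply $\partial_\sigma^j\nabla^n$ to \eqref{2D}. Apart from the transport and pressure terms, the terms containing $\partial_\sigma^j\nabla^nU$ have coefficients bounded by $C(n)(|A|+|\nabla U|)$. All other terms are products of factors already estimated. The $L^2$ energy estimate gives the claim.

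The functions $\Omega\,\partial_\sigma^j\zeta$ are odd in both variables and supported in $\{|z|\le3e^{2L}\}$. Their moments of order $0$ and $1$ vanish, so
\[
|\nabla^n\partial^j_\sigma\psi|\le e^{CL}(1+|z|)^{-2-n}\qquad(j\le1,\ n\le2).
\]
From $-\Delta p=2\dv(A_\perp\nabla^\perp\psi)+\dv\dv(U\otimes U)$ we get $\|\partial_\sigma p\|_{L^2(\R^2)}\le e^{CL}$.

For $N\ge1$ define
\[
u(x,t)=\big(0,\,U(z,t;\sigma)\big),\qquad\sigma=\chi\Big(\frac{x_1}{NG_1(t)}\Big).
\]
This field is symmetric and divergence free, and it vanishes for $|x_1|\ge2N$. Since $(\partial_t+a_1x_1\partial_1)\sigma=0$, it solves \eqref{EA} with $f=e_1\,\partial_\sigma p\,\partial_1\sigma$. The estimates above give \eqref{module} with $e^{CL}$ in place of $e^L$, and $|\partial_1u|\le e^{CL}/N$, where $C$ is independent of $N$. We take $N=e^{C_0L'}$, with $L'$ a large absolute multiple of $L$. Then $u$ is a module of size $L'$ with the stated properties.
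\end{proof}

\subsection{Chains of vortex rings}

Let $P_2\ge P_1\ge2$, and define
\[
\phi(y)=-\rho_1(y_1)\,\chi(y_2/P_2)\,\rho_3(y_3).
\]
Here $\rho_1\ge0$ is smooth, even and supported in $[-2P_1,2P_1]$, with $-1\le\rho_1'\le0$ on $\R_+$ and $\rho_1'=-1$ on $[1,P_1]$. The function $\rho_3\not\equiv0$ is fixed. It is smooth, odd, nonnegative on $\R_+$ and supported in $\{1\le|y_3|\le2\}$. Choose $R_0$ with $\supp\phi\subset\{|y|\le R_0-1\}$, and put
\[
\Sigma=\{|y|\le R_0,\ |y_3|\ge1/2\}.
\]

The \emph{ring of direction $1$ and amplitude $\beta>0$ over $A$} is the solution of \eqref{EA} with $f=0$ and
\[
u=\beta G_3^{-1}\,\mathbb P\big[\phi(G^{-1}x)e_3\big]\qquad\text{at }t=-1,
\]
where $\mathbb P$ is the Leray projection. (It is a pair of colliding elongated vortex rings.) Rings of direction $2$ are defined by exchanging the indices $1$ and $2$. We put
\[
\gamma=\beta g,\qquad q(y,t)=\beta^{-1}G_3\,u(Gy,t),\qquad b_i(t)=\partial_iu_i(0,t).
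\]

\begin{lem}\label{ring}
There are absolute constants $0<c_1\le1\le C_1$ with the following property. Given $\lambda\ge1$ and $\eta>0$, one can choose $P_1,P_2$ and $K,\kappa_0>0$ so that, for every strain $A$, every ring of direction $1$ with $\int\gamma\le\kappa_0$ exists on $[-1,0]$ and satisfies $\|q\|_{H^4}\le2\|\phi\|_{H^4}$ and
\begin{equation}\label{b}
\begin{gathered}
0\le b_1\le\beta\min(C_1,KG_3^{-2}),\qquad0\le b_2\le\eta\beta G_3^{-2},\\
b_1\ge c_1\beta G_2\quad\text{whenever }G_3\le e^{\lambda+2}.
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
In this proof $K$ denotes constants depending only on $\phi$. The field $q$ solves
\begin{equation}\label{q}
\partial_tq+(V\cdot\nabla)q+(A-a_3I)q+G^{-1}\nabla\pi=0,\qquad\dv(G^{-1}q)=0,
\end{equation}
where
\[
V=G^{-1}u(Gy)=\beta\,(G_2q_1,\ G_1q_2,\ G_3^{-2}q_3).
\]
Also $(\partial_lu)(Gy)=\beta(G_lG_3)^{-1}\partial_lq(y)$, and $(G_lG_3)^{-1}\le g$ for $l=1,2,3$. Hence
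\begin{equation}\label{V}
\|V\|_{H^n}\le\gamma\|q\|_{H^n},\qquad\|\nabla u\|_\infty\le C\gamma\|q\|_{H^3}.
\end{equation}
The matrix $A-a_3I$ is nonnegative, and the pressure drops out of the energy estimates in $y$. So, however large $A$ is,
\[
\tfrac d{dt}\|q\|_{H^4}\le C\gamma\|q\|_{H^4}^2 .
\]
The symbol of $\mathbb P$ is an orthogonal projection, so $\|q(-1)\|_{H^n}\le\|\phi\|_{H^n}$. For small $\kappa_0$ we obtain existence on $[-1,0]$ and the bound on $q$.

Write $(\curl u)(Gy)=\beta GW(y)$. Then
\[
\partial_tW+(V\cdot\nabla)W=(W\cdot\nabla)V,\qquad W(-1)=W_0:=(\partial_2\phi,-\partial_1\phi,0).
\]
Since $\int\|V\|_{C^1}\le K\kappa_0$, Cauchy's formula gives $\supp W\subset\Sigma$ and $\|W-W_0\|_\infty\le K\kappa_0$. By the Biot--Savart law and the identity $Gy\times GW=G^{-1}(y\times W)$,
\[
b_i=\frac3{4\pi}\int_{\R^3}\frac{x_i\,(x\times\curl u)_i}{|x|^5}\,dx=\frac{3\beta}{4\pi}\int_{\R^3}\frac{y_i\,(y\times W)_i}{|Gy|^5}\,dy .
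\]
With $W_0$ in place of $W$, the right-hand side becomes $\beta\bar b_i$, where
\[
\bar b_i=\frac3{4\pi}\int_{\R^3}\frac{y_iy_3\,\partial_i\phi}{|Gy|^5}\,dy\qquad(i=1,2).
\]
These integrands are nonnegative, and $G_3/2\le|Gy|\le R_0G_3$ on $\Sigma$. Thus $\bar b_i\ge G_3^{-5}/K$ and $|b_i/\beta-\bar b_i|\le K\kappa_0G_3^{-5}$. For small $\kappa_0$ it follows that $\frac12\beta\bar b_i\le b_i\le2\beta\bar b_i$.

The substitution $y_i=G_3z_i/G_i$, $i=1,2$, gives
\[
\bar b_1=\frac{3G_2}{4\pi}\int_{\R^3}\Big|\rho_1'\Big(\frac{G_3z_1}{G_1}\Big)\Big|\,\chi\Big(\frac{G_3z_2}{G_2P_2}\Big)\,\frac{|z_1|\,|y_3\rho_3(y_3)|}{(z_1^2+z_2^2+y_3^2)^{5/2}}\,dz_1dz_2dy_3 .
\]
The integrand vanishes for $|z_1|>2P_1/G_3$, so $\bar b_1\le C\min(1,P_1^2G_3^{-2})$. Choose $P_1=2e^{2\lambda+4}$. If $G_3\le e^{\lambda+2}$, then $1\le G_3/G_i\le P_1/2$ for $i=1,2$. The first two factors in the integral then equal $1$ for $1\le z_1\le2$, $|z_2|\le1$, and so $\bar b_1\ge cG_2$.

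Finally, $\partial_2\phi$ is supported in $\{P_2\le|y_2|\le2P_2\}$, and $G_2G_3\ge1$. Therefore
\[
\bar b_2\le\frac{CP_1^2P_2}{(G_2P_2+G_3)^5}\le\frac{CP_1^2P_2}{(G_2P_2)^{3/2}G_3^{7/2}}\le CP_1^2P_2^{-1/2}G_3^{-2}.
\]
We choose $P_2$ large, and then $\kappa_0$ small.
\end{proof}

We now fix the parameters. Put
\begin{equation}\label{mu}
C_2=e^2/c_1,\qquad\mu=3C_1C_2\lambda,\qquad\eta=\mu^{-4},
\end{equation}
where $\lambda\ge1$ is so large that $e^\lambda\ge\mu^3$. Note that $\mu\ge e^2$. From here on $\phi$, $R_0$ and $K$ are absolute as well.

A \emph{chain of $m$ rings over $A$} is a sequence $u^1,\dots,u^m$, where $u^j$ is a ring of either direction and of amplitude $\beta_j$ over $A^j$, and
\[
A^1=A,\qquad A^{j+1}=A^j+\nabla u^j(0,\cdot),\qquad\gamma_j:=\beta_jg^j,\qquad\int\gamma_j\le\kappa .
\]
Here $\kappa\le\min(\kappa_0,1)$ is a small absolute constant, fixed by the next lemma. By \eqref{b} each $A^j$ is a strain. We call $A^*=A^{m+1}$ the \emph{final strain}.

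We shall realize a chain by one solution of \eqref{EA}. It is essential that the ratio of consecutive length scales does not depend on $A$.

\begin{lem}\label{chain}
If $\kappa$ is small, the following holds. Given a chain of $m$ rings over $A$, with $\int|A|\le L$ and $m^2\le L$, there is a module $u$ of size $CL$ over $A$ such that
\[
\|\curl u\|_\infty\le C\max_j\gamma_j,\qquad\|\nabla u\|_\infty\le C\sum_j\gamma_j,\qquad|A+\nabla u(0,\cdot)-A^*|\le e^{-m}\sum_j\gamma_j .
\]
\end{lem}

\begin{proof}
Let $R=e^{C'm}$, with a large absolute constant $C'$, and let $\ell_j=R^{-j}$. Let $u$ solve \eqref{EA} with $f=0$ and datum $\sum_j\ell_ju^j(x/\ell_j,-1)$. Transport the initial vorticity of the $j$-th summand, as a vector field, by $Ax+u$. Call the result $\tilde w^j$, and let $\tilde u^j$ be its Biot--Savart velocity. These velocities are symmetric, and $u=\sum_j\tilde u^j$. Put
\[
\tilde q^j(y,t)=(\beta_j\ell_j)^{-1}G_3^j\,\tilde u^j(\ell_jG^jy,t),\qquad r_j(t)=\ell_jG_3^j(t).
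\]
At $t=-1$, $\tilde q^j$ equals the field $q^j$ of the ring $u^j$. We work on a time interval starting at $-1$ on which, for all $j$,
\begin{equation}\label{boot}
\|\tilde q^j\|_{H^4}\le4\|\phi\|_{H^4},\qquad\supp\tilde w^j\subset\ell_jG^j\Sigma .
\end{equation}
Until \eqref{boot} has been improved, suprema and integrals in time refer to this interval.

\medskip\noindent\emph{Step 1: the field of the other rings.}
By \eqref{V}, $\|\nabla\tilde u^j\|_\infty\le C\gamma_j$. The support of $\tilde w^j$ lies in the shell $\{r_j/2\le|x|\le R_0r_j\}$. Since $G_3^{j+1}\le e^{C\kappa}G_3^j\le2G_3^j$, we have $r_{j+1}\le2r_j/R$. In particular the shells are disjoint.

Fix $j$ and write $Ax+u=A^jx+\tilde u^j+\xi$, so that
\[
\xi=\sum_{l<j}\big(\tilde u^l-\nabla u^l(0,t)x\big)+\sum_{l>j}\tilde u^l .
\]
If $R\ge64R_0$, then $\xi$ is harmonic in $\{r_j/8<|x|<8R_0r_j\}$. We claim that in this region
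\begin{equation}\label{xi}
|\xi|\le C\varepsilon_jr_j,\qquad\text{where}\quad\varepsilon_j=\sum_{l<j}\gamma_l\|\tilde q^l-q^l\|_{H^3}+\frac1R\sum_l\gamma_l .
\end{equation}
For $l<j$ the field $\tilde u^l$ is harmonic in $\{|x|<r_l/2\}$, so $|\tilde u^l-\nabla\tilde u^l(0,t)x|\le C\gamma_lr_j^2/r_l$. Moreover, as in \eqref{V},
\begin{equation}\label{diff}
|\nabla\tilde u^l(0,t)-\nabla u^l(0,t)|\le C\gamma_l\|\tilde q^l-q^l\|_{H^3}.
\end{equation}
For $l>j$ the Biot--Savart law gives $|\tilde u^l|\le C\gamma_lr_l$. This proves \eqref{xi}.

\medskip\noindent\emph{Step 2: an extension adapted to the anisotropy.}
Rescale so that $\ell_j=1$, and write $G=G^j$. Then $r_j=G_3$. Let $\bar\xi$ be the product of $\xi$ and a fixed smooth function of $|x|/r_j$, equal to $1$ on $[1/2,R_0]$ and supported in $[1/4,4R_0]$. The component $\bar\xi_i$ is odd in $x_i$. By \eqref{xi} and interior estimates for harmonic functions,
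\[
\bar\xi_i(x)=x_i\,h_i(x/G_3),\qquad\|h_i\|_{C^5(\R^3)}\le C\varepsilon_j .
\]
We now cut off each component in its own variable only:
\[
\hat\xi_i(x)=\chi\Big(\frac{x_i}{R_0G_i}\Big)\,\bar\xi_i(x).
\]
Then $\hat\xi=\xi$ on $\supp\tilde w^j$. The field $\hat\xi$ need not be divergence free. Put $E(y)=G^{-1}\hat\xi(Gy)$ and $S_{li}(y)=(\partial_l\hat\xi_i)(Gy)$. With $\varphi(r)=r\chi(r/R_0)$,
\[
E_i=\varphi(y_i)\,h_i,\qquad S_{li}=\delta_{li}\,\varphi'(y_i)\,h_i+\frac{G_i}{G_3}\,\varphi(y_i)\,\partial_lh_i,
\]
where $h_i$ and $\partial_lh_i$ are evaluated at $Gy/G_3$. All entries of $G/G_3$ are at most $1$. Hence
\begin{equation}\label{ES}
\|E\|_{C^4}+\|S\|_{C^4}\le C\varepsilon_j .
\end{equation}

\medskip\noindent\emph{Step 3: energy estimates.}
The equation for $\tilde w^j$ says that $\partial_t\tilde u^j+\tilde w^j\times(Ax+u)$ is a gradient. In this expression we may replace $Ax+u$ by $\hat u=A^jx+\tilde u^j+\hat\xi$. We use the identity
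\[
\tilde w^j\times\hat u=(\hat u\cdot\nabla)\tilde u^j+\sum_i\tilde u_i^j\,\nabla\hat u_i-\nabla(\hat u\cdot\tilde u^j).
\]
Dropping the index $j$ on $\tilde q$ and $q$, we obtain in place of \eqref{q}
\[
\partial_t\tilde q+((\tilde V+E)\cdot\nabla)\tilde q+(A^j-a^j_3I)\tilde q+S\tilde q+G^{-1}\nabla\tilde\pi=0,\qquad\dv(G^{-1}\tilde q)=0 .
\]
Here $\tilde V$ is formed from $\tilde q$ as $V$ is from $q$. By \eqref{V}, \eqref{boot} and \eqref{ES},
\begin{equation}\label{H4}
\tfrac d{dt}\|\tilde q\|_{H^4}\le C(\gamma_j+\varepsilon_j)\|\tilde q\|_{H^4}.
\end{equation}
The difference $\tilde q-q$ is transported by $\tilde V+E$, with the same nonnegative matrix and with the source $-((\tilde V-V+E)\cdot\nabla)q-S\tilde q$. Since $q$ and $\tilde q$ are bounded in $H^4$,
\[
\tfrac d{dt}\|\tilde q-q\|_{H^3}\le C\gamma_j\|\tilde q-q\|_{H^3}+C\varepsilon_j .
\]
So $d_j=\sup_t\|\tilde q^j-q^j\|_{H^3}$ satisfies
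\[
d_j\le C\int\varepsilon_j,\qquad\int\varepsilon_j\le\sum_{l<j}d_l+\frac mR .
\]
By induction $\int\varepsilon_j\le(1+C)^jm/R$. If $C'$ is large, then $d_j+\int\varepsilon_j\le R^{-1/2}$ for all $j\le m$.

For small $\kappa$ and large $C'$, \eqref{H4} now gives $\|\tilde q^j\|_{H^4}\le2\|\phi\|_{H^4}$. In the variable $y$ the support of $\tilde w^j$ moves with velocity $\tilde V+E$. Its displacement is thus at most $C\kappa+CR^{-1/2}\le1/4$. Both parts of \eqref{boot} are improved. Since $\int\|\nabla u\|_\infty\le Cm$, the solution exists and satisfies \eqref{boot} on $[-1,0]$.

\medskip\noindent\emph{Step 4: conclusion.}
The three inequalities of the lemma follow from $\|\nabla\tilde u^j\|_\infty\le C\gamma_j$, the disjointness of the shells, and \eqref{diff}. We have $G_3^j\le2^me^L$, and therefore $\beta_j\le2^me^L$. Also $\ell_j^{-1}\le e^{C'm^2}$. So $\|u(-1)\|_{H^6}\le e^{CL}$, and $\|u\|_{H^6}\le e^{CL}$ by \eqref{Hk}. The vorticity has mean zero and is supported in $\{|x|\le e^L\}$. Hence $|\nabla^nu|\le e^{CL}(1+|x|)^{-3-n}$ for $n=0,1$. Thus $u$ is a module of size $CL$.
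\end{proof}

\subsection{A chain which stretches at the rate $1/|t|$}

\begin{lem}\label{pump}
Let $s$ be larger than an absolute constant, and let $\Lambda\ge1$. Let $A$ be a strain with $|A|\le e^s$ and $M_1,M_2\le\Lambda e^{-s}$. Then there are $\tau_*\in[e^{-Cs},e^{-9s}]$ and a chain of $m$ rings over $A$, with $s^2\le m\le C\Lambda s^3$, such that
\[
\gamma_j(t)\le\frac C{s(\tau_*+|t|)},\qquad|A^*|\le\frac1{\tau_*},\qquad M_1^*,M_2^*\le C\tau_*,\qquad\int G_1^*\ge cs\tau_* .
\]
\end{lem}

\begin{proof}
\emph{Step 1: blocks.}
A \emph{state} is a pair $(A,\tau)$ with $\tau\le1$ and $|A|\le1/\tau$. We put $\Lambda_i=M_i/\tau$. A \emph{block of direction $1$} is the chain over $A$ consisting of $n$ rings of direction $1$ and amplitude $B/n$, where
\[
B=C_2\lambda/\tau,\qquad n=\Big\lceil sB\int g\Big\rceil .
\]
Since $g^j\le g$, each ring has $\int\gamma_j\le1/s\le\kappa$. Let $A^+$ be the final strain, and let $\tau^+=\tau/\mu$. By \eqref{b} and \eqref{mu}, $(A^+,\tau^+)$ is a state, and
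\begin{equation}\label{inc}
0\le a_1^+-a_1\le\frac C\tau\,G_3^{-2},\qquad0\le a_2^+-a_2\le\frac1{3\mu^3\tau}\,G_3^{-2}.
\end{equation}
We claim that
\begin{equation}\label{gain}
\int_{-\tau}^0(a_1^+-a_1)\ge\lambda .
\end{equation}
If not, every strain $A^j$ of the block has $G_3^j\le e^{\lambda+2}$ and $G_2^j\ge e^{-2}$ on $[-\tau,0]$. Then \eqref{b} bounds the integral from below by $c_1e^{-2}B\tau=\lambda$, a contradiction.

By \eqref{gain}, $M_1^+\le\max(\tau,e^{-\lambda}M_1)$, while $M_2^+\le M_2$. As $e^\lambda\ge\mu^3$,
\begin{equation}\label{Lam}
\Lambda_1^+\le\max(\mu,\mu^{-2}\Lambda_1),\qquad\Lambda_2^+\le\mu\Lambda_2 .
\end{equation}
Blocks of direction $2$ have the same properties with the indices exchanged. We write $(i,k)$ for a block of direction $i$ followed by one of direction $k$.

\medskip\noindent\emph{Step 2: preparation.}
Let $J=\lceil s\rceil$. We start from $(A,e^{-s})$ and apply the pair $(1,2)$ a total of $J$ times. By \eqref{Lam}, each pair replaces $\Lambda_i$ by at most $\max(\mu^2,\Lambda_i/\mu)$, for $i=1,2$. Initially $\Lambda_i\le\min(\Lambda,e^s)$. We therefore reach a state $(A^{(0)},\tau_0)$ with $\Lambda_1,\Lambda_2\le\mu^2$.

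\medskip\noindent\emph{Step 3: feedback.}
Given $(A^{(r)},\tau_r)$, put $X_r=D_1^{(r)}+\log\tau_r$. For $0\le r<J$ we obtain $(A^{(r+1)},\tau_{r+1})$ by applying
\[
(1,2)\quad\text{if }X_r\le X_0,\qquad\qquad(2,2)\quad\text{if }X_r>X_0 .
\]
Thus $\tau_r=\tau_0\mu^{-2r}$. By \eqref{Lam}, each of these blocks starts from a state with $\Lambda_2\le\mu^3$. For such a state
\begin{equation}\label{tail}
G_3^{-2}\le G_2^2\le\min(1,\mu^6\tau^2/t^2),\qquad\int G_3^{-2}\le2\mu^3\tau .
\end{equation}
By \eqref{inc} and \eqref{gain}, a block of direction $1$ raises $D_1$ by an amount in $[\lambda,C]$, and a block of direction $2$ raises it by an amount in $[0,1]$. Since $2<2\log\mu<\lambda$, the pair $(1,2)$ increases $X$ and the pair $(2,2)$ decreases it, each by at most $C$. Consequently
\[
|X_r-X_0|\le C\qquad(0\le r\le J).
\]

Let $F_r(t)=\exp\int_{-1}^ta_1^{(r)}$. Then $G_1^{(r)}=F_r/F_r(0)$, and
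\[
F_r(-\tau_r)\approx F_r(0)=e^{X_r}/\tau_r\approx e^{X_0}/\tau_r .
\]
By \eqref{inc} and \eqref{tail}, $0\le\log(F_{l+1}(t)/F_l(t))\le C\tau_l/|t|$. We sum this over $l\ge r$. For $r\le r'\le J$ and $|t|\ge\tau_r$ we get $F_{r'}(t)\approx F_r(t)$.

It follows that $|t|F_{r'}(t)\approx e^{X_0}$ at the points $t=-\tau_r$, $0\le r\le r'$. By monotonicity of $F_{r'}$, the same holds whenever $\tau_{r'}\le|t|\le\tau_0$. For $|t|\ge\tau_0$ we have
\[
|t|F_{r'}(t)\le C|t|F_0(t)\le CM_1^{(0)}F_0(0)\le Ce^{X_0}.
\]
Dividing by $F_{r'}(0)$, we find for every $r'\le J$
\begin{equation}\label{flat}
M_1^{(r')}\le C\tau_{r'},\qquad G_1^{(r')}(t)\ge c\,\tau_{r'}/|t|\quad\text{for }\tau_{r'}\le|t|\le\tau_0 .
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
Our chain is the concatenation of the $4J$ blocks, and $\tau_*=\tau_J=e^{-s}\mu^{-4J}$. The claims on $A^*=A^{(J)}$ follow from \eqref{flat} and \eqref{Lam}.

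Every block starts from a state with $\Lambda_1,\Lambda_2\le C\Lambda$ and $M_i\ge\tau/e\ge e^{-Cs}$. By \eqref{G}, this state has $\tau/e\le\int g\le C\Lambda s\tau$. Hence $s\le n\le C\Lambda s^2$, which gives the bounds on $m$.

Finally, $\gamma_j$ is nondecreasing, so $|t|\gamma_j(t)\le\int\gamma_j\le1/s$. Since $g^j\ge1/e$ on $[-\tau_*,0]$, also $\gamma_j\le\beta_j\le e/(s\tau_*)$.
\end{proof}

\subsection{The iteration}

We call $(v,s,L)$ \emph{admissible} if $v$ is a flow of size $L$ whose strain satisfies
\[
a_1,a_2\ge\frac1s,\qquad|A|\le e^s,\qquad\Lambda^2s^7\le L\le e^{3s},\qquad\text{where }\ \Lambda=\max(s,\,e^sM_1,\,e^sM_2).
\]
In particular $L\ge s^9$.

\begin{prop}\label{step}
There are absolute constants $s_0,Q>1$ with the following property. Let $(v,s,L)$ be admissible, let $s\ge s_0$, and let $k\in\{1,2\}$. Then there is an admissible triple $(v',s',QL)$, with $9s\le s'\le Cs$, such that
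\begin{itemize}
\item[(i)] $\displaystyle\|\curl v'(t)\|_\infty\le\|\curl v(t)\|_\infty+\frac C{s'(e^{-s'}+|t|)}$ on $[-1,0]$;
\item[(ii)] the strain $A'$ of $v'$ satisfies $a_i'\ge a_i-e^{-s}$ for $i=1,2$, and $D_k'\ge cL$;
\item[(iii)] $v'(-1)-v(-1)$ is supported in $\{|x|\le e^{-L}\}$, and
\[
\|\nabla v'(-1)-\nabla v(-1)\|_\infty\le e^{Cs-\min(D_1,D_2)}+Ce^{-L}.
\]
\end{itemize}
\end{prop}

\begin{proof}
By exchanging $x_1$ and $x_2$ we may assume $k=2$. We attach three modules in turn by Lemma \ref{glue}. Each time the size is multiplied by an absolute constant. Each time, as we shall see, the strain at the origin differs from the intended one by at most $e^{-2s}$. Such an error changes $G_1,G_2$ by a factor at most $2$. It also keeps $a_1,a_2$ positive, so the new solution is again a flow.

\medskip\noindent\emph{Step 1: the chain.}
Take the chain of Lemma \ref{pump}, and write $\tau=\tau_*$. Since $m^2\le C\Lambda^2s^6\le L$, Lemmas \ref{chain} and \ref{glue} give a flow $v^I$ of size $CL$. Because $m\ge s^2$, its strain satisfies
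\[
|A^I-A^*|\le e^{-L}+Cme^{-m}/\tau\le e^{-2s}.
\]
Therefore
\begin{equation}\label{I}
|A^I|\le\frac2\tau,\qquad G_1^I,G_2^I\le\frac{C\tau}{\tau+|t|},\qquad\int G_1^I\approx s\tau .
\end{equation}

\medskip\noindent\emph{Step 2: large stretching of $e_2$.}
Apply Lemma \ref{planar} to $v^I$ with $i=1$ and
\[
\Omega_1=\delta_0\,G_1^I\Big/\int G_1^I .
\]
By \eqref{I},
\[
\Omega_1\le\frac C{s(\tau+|t|)},\qquad\text{and}\qquad\Omega_1\ge\frac c{s\tau}\quad\text{on }[-\tau,0].
\]
Lemma \ref{glue} gives a flow $v^{II}$ of size $CL$, with an error at most $e^{-L}$ in the strain. Put $\hat\tau=s\tau/L<\tau$. Then
\[
D_2^{II}\ge cL,\qquad M_1^{II}\le C\tau,\qquad|A^{II}|\le C/\hat\tau,\qquad a_2^{II}\ge c/\hat\tau\quad\text{on }[-\tau,0].
\]
Since $\hat\tau\ge e^{-Cs}$ and $L/s\ge s^8$, it follows that
\begin{equation}\label{II}
\int G_2^{II}\le C\hat\tau+e^{-cL/s}\le C\hat\tau,\qquad G_2^{II}\ge c\quad\text{on }[-\hat\tau,0].
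\end{equation}

\medskip\noindent\emph{Step 3: correction of $M_1$.}
The time scale has dropped from $\tau$ to $\hat\tau$, but $M_1$ has not. We apply Lemma \ref{planar} to $v^{II}$ with $i=2$ and
\[
\Omega_2=C_3\,G_2^{II}/\tau,
\]
where $C_3$ is a large absolute constant. This is allowed, because \eqref{II} gives $\int\Omega_2\le CC_3s/L\le1/s\le\delta_0$ for large $s$. Let $v'$ be the flow given by Lemma \ref{glue}.

The module increases $\int_{-\hat\tau}^0a_1$ by at least $cC_3L\hat\tau/\tau=cC_3s$. We fix $C_3$ so that this is at least $3s\ge\log L$. Then
\[
M_1'\le\max(\hat\tau,\,C\tau/L)\le C\hat\tau,\qquad M_2'\le2\int G_2^{II}\le C\hat\tau,\qquad|A'|\le C_4L/\tau,
\]
with an absolute constant $C_4\ge1$. Define $s'$ by $e^{s'}=C_4L/\tau$. Then $9s\le s'\le Cs$.

\medskip\noindent\emph{Step 4: verification.}
Apart from the three errors, $a_1$ and $a_2$ have only increased. This gives (ii), and $a_i'\ge1/s-e^{-s}\ge1/s'$.

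Since $e^{s'}\hat\tau=C_4s$, we have $\Lambda'\le Cs$. So $(\Lambda')^2(s')^7\le Cs^9\le CL$. Choose $Q$ larger than this constant, and so large that $v'$ has size $QL$. For large $s_0$ we also have $QL\le e^{27s}\le e^{3s'}$. Thus $(v',s',QL)$ is admissible.

The supremum of the vorticity has increased by at most
\[
C\max_j\gamma_j+\Omega_1+\Omega_2+Ce^{-L}.
\]
Each term is bounded both by $C/(s|t|)$ and by $C/\tau\le Ce^{s'}/s$. For $\Omega_2$ we use here that $|t|\Omega_2(t)\le\int\Omega_2$. This proves (i).

At $t=-1$ the gradient has changed by at most
\[
C\sum_j\gamma_j(-1)+CL\big(\Omega_1(-1)+\Omega_2(-1)\big)+Ce^{-L}\le\frac{CL}\tau\,g(-1)+Ce^{-L}.
\]
Since $g(-1)=e^{-\min(D_1,D_2)}$ and $L/\tau\le e^{Cs}$, this gives the estimate in (iii). The claim on the support comes from Lemma \ref{glue}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
The field $\curl\big(\chi(|x|)\,(x_2x_3,-x_1x_3,0)\big)$ is smooth, symmetric and compactly supported. Its gradient at the origin is $\diag(1,1,-2)$. Let $v^1$ be the solution of \eqref{euler} which equals a small positive multiple of this field at $t=-1$. By local existence and the scaling of time, $v^1$ exists on $[-1,0]$, and $a_1,a_2$ have a positive lower bound there. Since $M_i\le1$, the triple $(v^1,s_1,e^{3s_1})$ is admissible for all large $s_1$. Fix such an $s_1\ge s_0$.

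We apply Proposition \ref{step} repeatedly, with $k=1$ and $k=2$ in turn. This gives admissible triples $(v^n,s_n,L_n)$ with $s_{n+1}\ge9s_n$ and $L_{n+1}=QL_n$. Superscripts $n$ now refer to the strain of $v^n$.

\medskip\noindent\emph{The initial data.}
By (ii), for $n\ge3$,
\begin{equation}\label{D}
\min(D_1^n,D_2^n)\ge cL_{n-2}-1=cQ^{-2}L_n-1 .
\end{equation}
Let $\delta^n=v^{n+1}(-1)-v^n(-1)$. Since $L_n\ge s_n^9$, (iii) and \eqref{size} give for large $n$
\[
\|\nabla\delta^n\|_\infty\le e^{-cL_n},\qquad\|\nabla^2\delta^n\|_\infty\le Ce^{QL_n},\qquad\supp\delta^n\subset\{|x|\le e^{-L_n}\}.
\]
Choose $\alpha>0$ with $\alpha Q<(1-\alpha)c$. By interpolation, $\sum_n\|\delta^n\|_{C^{1,\alpha}}<\infty$. So $v^n(-1)$ converges in $C^{1,\alpha}\cap L^2$. The limit has compact support. It is smooth outside the origin, where the sum is locally finite.

\medskip\noindent\emph{The vorticity.}
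By (i),
\[
\|\curl v^n(t)\|_\infty\le\sup_t\|\curl v^1\|_\infty+\sum_{l\ge2}\frac C{s_l(e^{-s_l}+|t|)} .
\]
Fix $t<0$ and put $\sigma=\log(e/|t|)$. The $s_l$ grow at least geometrically. So the terms with $s_l\ge\sigma/2$ add up to at most $C/(\sigma|t|)$. The other terms add up to at most $Ce^{\sigma/2}\le C/(\sigma|t|)$. Hence all the $v^n$ satisfy \eqref{rate} with one constant.

\medskip\noindent\emph{The limit.}
By \eqref{Z3}, the sequence $v^n$ is bounded in $L^\infty(-1,t_1;C^{1,\alpha})$ for every $t_1<0$. The $L^2$ estimate for the difference of two solutions shows that it is a Cauchy sequence in $C([-1,t_1];L^2)$. By interpolation it converges in $C([-1,t_1];C^1)$. The limit $v$ is a classical solution of class $C^{1,\alpha}$ on $[-1,0)$, and it satisfies \eqref{rate}.

Finally, (ii) gives $\partial_1v_1(0,t)\ge a_1^n(t)-1$ for all $n$ and all $t<0$. By \eqref{D},
\[
\int_{-1}^0\|\nabla v(t)\|_\infty\,dt\ge\sup_n\,(D_1^n-1)=+\infty .
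\]
Therefore $v$ blows up at $t=0$.
\end{proof}

\end{document}
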